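# Pure Subtype Systems Are Type Safe, and Expansion Postponement Is False

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove type safety for Hutchins' Pure Subtype Systems, a problem open since 2010. The proof adapts the domain-theoretic method that Carneiro et al. introduced for definitional inversion without normalisation. We then show that the commutation conjecture, to which Hutchins had reduced type safety, is false even for well-formed terms. The same construction refutes the Expansion Postponement conjecture for Pure Type Systems (TLCA Problem 23).

## 1. Introduction

### Previous results

Hutchins' calculus [8] replaces typing by subtyping. It has dependent functions, bounded quantification and a top element. It encodes Type:Type, so it does not normalise.

Hutchins proved progress and preservation *assuming* transitivity elimination. He reduced that assumption to the conjecture that two reduction relations commute, and left the conjecture open. The best subsequent result is by Pasquale and García-Pérez [11]. They prove commutation for a different, machine-based calculus, in which the parameter of an applied function cannot be promoted directly to its bound, and they outline a path to its type safety. Related calculi with a complete metatheory omit the top type [17] or replace conversion by explicit casts [16].

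Hutchins' conjecture says that β-expansions can be postponed to the end of a subtyping derivation. The corresponding conjecture for typing in Pure Type Systems (PTSs) is *Expansion Postponement*. It is attributed to Barendregt, was published by Pollack in 1992 [13], and is Problem 23 of the TLCA list [15]. Poll [12] proved it for weakly normalising PTSs; see [14, 15] for other partial results. It is necessary for the completeness of Pollack's type-checking algorithm [13] and for cut elimination in the sequent calculus of Gutiérrez and Ruiz [7].

### New results

The notation is defined in Sections 2, 6 and 7.

**Theorem 1 (type safety).** The following hold in Hutchins' calculus.

1. *Inversion.* The judgement Γ ⊢ Top ≤wf λx≤A.t never holds. If Γ ⊢ λx≤A.t ≤wf λx≤A′.t′, then Γ ⊢ A ≡wf A′ and Γ, x≤A ⊢ t ≤wf t′.
2. *Preservation.* If Γ ⊢ t wf and t → t′, then Γ ⊢ t ≡wf t′. Hence Γ ⊢ t ≤wf u implies Γ ⊢ t′ ≤wf u.
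3. *Progress.* A term well-formed in the empty context is Top, is an abstraction, or has a weak head redex.

**Theorem 2 (commutation fails).** In the context b≤Top there is a term t such that t ≤wf b holds but is not derivable algorithmically. The term (λy≤b.y) t is well-formed and refutes Hutchins' conjecture.

**Theorem 3 (Expansion Postponement fails).** The PTS λ∗ has a typable term that has no type at all once the conversion rule is replaced by the reduction rule.

Thus the normalisation hypothesis in Poll's theorem cannot be dropped, even for a PTS with one sort.

### Method

Carneiro et al. [3], building on Coquand and Huber [6], interpret types as finitary projections of a domain. A function projects its argument onto its domain before using it. Syntactic equations are then read off from finite observations, in the environment that sends every variable to ⊥.

We follow this plan with the projections d ↦ d ∩ a, whose images are the singleton types noted in the conclusion of [3]. Every element is then a type, and subtyping becomes the information order, so transitivity is automatic. We also store syntactic equivalence classes inside the finite observations. This merges the model and the logical relation into one construction.

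Theorem 2 uses Theorem 1 and a syntactic construction. Theorem 3 uses only that construction.

Throughout, terms are taken up to renaming and bound variables are chosen fresh. We write → for one β-step anywhere in a term, including annotations, and ↠ for its reflexive-transitive closure.

## 2. Pure Subtype Systems

Terms and contexts are

  t, s, u, A ::= x | Top | λx≤A.t | t s,    Γ ::= ∅ | Γ, x≤A.

The symbol ◁ stands for ≤ or ≡. The judgement Γ ⊢ t ◁wf u abbreviates the three judgements Γ ⊢ t wf, Γ ⊢ u wf and Γ ⊢ t ◁ u. Contexts that do not change are omitted.

**Well-formedness.**

- The context ∅ is well-formed. If Γ ⊢ A wf and x is not declared in Γ, then Γ, x≤A is well-formed.
- In a well-formed context, Top and all declared variables are well-formed.
- If Γ, x≤A ⊢ t wf, then Γ ⊢ λx≤A.t wf.
- If t ≤wf λx≤A.Top and s ≤wf A, then t s wf.

**Subtyping and equivalence.**

| Rule | Premises | Conclusion |
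|---|---|---|
| refl | | x ≡ x and Top ≡ Top |
| sym | u ≡ t | t ≡ u |
| eq | t ≡ u | t ≤ u |
| trans | s ◁ t, t ◁ u, t wf | s ◁ u |
| top | | t ≤ Top |
| var | x≤A is in Γ | x ≤ A |
| fun | A ≡ A′ and Γ, x≤A ⊢ t ◁ t′ | λx≤A.t ◁ λx≤A′.t′ |
| app | t ◁ t′, s ≡ s′ | t s ◁ t′ s′ |
| β | | (λx≤A.t) s ≡ t[s/x] |

The model will validate β only when the argument is below the bound. We therefore begin with a *strict system*, written ⊩. It has the same rules with two changes:

- each rule in the table also requires both sides of its conclusion to be well-formed;
- rule β also requires s ≤ A.

Proposition 9 will show that the two systems agree on well-formed terms.

A substitution is a map from variables to terms. Write σ : Δ → Γ if both contexts are strictly well-formed and Δ ⊩ σ(x) ≤ Aσ for every x≤A in Γ. For two such substitutions, write σ ≡ σ′ if Δ ⊩ σ(x) ≡ σ′(x) for every x declared in Γ.

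**Lemma 4.** Let J be a judgement t wf or t ◁ u.

1. If Γ ⊩ J, then Γ is well-formed and declares the free variables of J. A derivation in Γ, x≤A contains a smaller derivation of Γ ⊩ A wf. Immediate subterms of a well-formed term are well-formed, the body of an abstraction being taken in the extended context.
2. If Γ ⊩ J, and Δ is well-formed and contains all declarations of Γ, then Δ ⊩ J.
3. If Γ ⊩ t wf, then Γ ⊩ t ≡ t.
4. If Γ ⊩ J and σ : Δ → Γ, then Δ ⊩ Jσ.
5. If Γ ⊩ t wf and σ ≡ σ′ : Δ → Γ, then Δ ⊩ tσ ≡ tσ′.

*Proof.* Parts 1 and 2 are inductions on the height of the derivation. Part 3 is an induction on t, using refl, fun and app.

For part 4, induct on height. Rule var and the well-formedness of variables follow from the assumption on σ. Rule refl follows from part 3. At a binder x≤A, part 1 and the induction hypothesis give Δ ⊩ Aσ wf. By part 2 and var, we get σ[x↦x] : (Δ, x≤Aσ) → (Γ, x≤A), so the induction hypothesis applies under the binder. All other rules commute with substitution.

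For part 5, induct on t. Part 4 supplies the well-formedness premises. At λx≤A.u, the induction hypothesis gives Aσ ≡ Aσ′. So σ[x↦x] and σ′[x↦x] are equivalent substitutions (Δ, x≤Aσ) → (Γ, x≤A). Apply the induction hypothesis to u and use fun. The other cases are immediate. ∎

The identity is a substitution Γ → Γ for well-formed Γ. Part 4 also lets us substitute any s ≤ A for a final declaration x≤A, or replace its bound by an equivalent one.

## 3. The model

Fix a strictly well-formed context Δ. Relate terms s and s′ if s = s′ or Δ ⊩ s ≡ s′. This is an equivalence relation; write [s] for the class of s.

*Tokens* are generated inductively by

  τ ::= top | bd(c) | (c, d, τ),

where c is a class and d is a finite set of tokens. The token bd(c) observes an abstraction whose bound has class c. The token (c, d, τ) observes that an argument of class c with observations d gives a result with observation τ.

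Let D be the set of all sets of tokens, ordered by inclusion. Its compact elements are the finite sets. It is a labelled version of the graph models of Plotkin, Scott and Engeler.

For any term t, substitution σ, and map ρ from variables to D, define ⟦t⟧σρ ∈ D by recursion on t:

- ⟦x⟧σρ = ρ(x).
- ⟦Top⟧σρ is the set of all tokens.
- ⟦t s⟧σρ = { τ : ([sσ], d, τ) ∈ ⟦t⟧σρ for some finite d ⊆ ⟦s⟧σρ }.
- ⟦λx≤A.t⟧σρ consists of bd([Aσ]) and all tokens ([s], d, τ) such that

  Δ ⊩ s ≤ Aσ  and  τ ∈ ⟦t⟧ (σ[x↦s]) (ρ[x ↦ d ∩ ⟦A⟧σρ]).

The value depends only on the restrictions of σ and ρ to the free variables of the term.

**Lemma 5.**

1. The map ρ ↦ ⟦t⟧σρ is monotone and preserves pointwise directed unions.
2. ⟦t[s/x]⟧σρ = ⟦t⟧ (σ[x↦sσ]) (ρ[x↦⟦s⟧σρ]).
3. If Γ ⊩ t wf and σ ≡ σ′ : Δ → Γ, then ⟦t⟧σρ = ⟦t⟧σ′ρ for every ρ.

*Proof.* Each part is an induction on t.

In part 1, the application case uses the finiteness of d. The abstraction case uses the continuity of ρ ↦ ρ[x ↦ d ∩ ⟦A⟧σρ], which follows from the induction hypothesis for A.

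In part 2, labels and side conditions agree because (u[s/x])σ = u(σ[x↦sσ]) for every u. Updating σ and ρ at a fresh bound variable changes neither sσ nor ⟦s⟧σρ.

In part 3, labels agree by Lemma 4(5). At an abstraction with bound A, the conditions s ≤ Aσ and s ≤ Aσ′ are equivalent by trans. For such s we have σ[x↦s] ≡ σ′[x↦s] : Δ → (Γ, x≤A). The induction hypotheses for the bound and the body finish the case. ∎

Say that (σ, ρ) *fits* Γ if σ : Δ → Γ and ρ(x) ⊆ ⟦A⟧σρ for every x≤A in Γ.

**Proposition 6 (soundness).** Let (σ, ρ) fit Γ. If Γ ⊩ t ≤ u, then ⟦t⟧σρ ⊆ ⟦u⟧σρ. If Γ ⊩ t ≡ u, the two sets are equal.

*Proof.* Induct on the derivation, for all fitting pairs at once. Rules refl, sym, eq, trans and top are properties of inclusion. Rule var holds because the pair fits.

*Rule app.* Lemma 4(4) gives [sσ] = [s′σ], and the induction hypothesis gives ⟦s⟧σρ = ⟦s′⟧σρ. The clause for application is monotone in the value of the operator.

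*Rule fun.* Lemma 4(4) gives Δ ⊩ Aσ ≡ A′σ. So the two abstractions have the same bd token and admit the same arguments s. The induction hypothesis gives ⟦A⟧σρ = ⟦A′⟧σρ. For each admitted s and *every* finite d, the pair

  (σ[x↦s], ρ[x ↦ d ∩ ⟦A⟧σρ])

fits Γ, x≤A. Apply the induction hypothesis for the bodies to this pair.

*Rule β.* The extra premise s ≤ A gives Δ ⊩ sσ ≤ Aσ and, by induction, ⟦s⟧σρ ⊆ ⟦A⟧σρ. So d ∩ ⟦A⟧σρ = d whenever d ⊆ ⟦s⟧σρ. By Lemma 5(3), any representative of [sσ] used in the abstraction clause can be replaced by sσ. Letting d range over the finite subsets of ⟦s⟧σρ, we get

  ⟦(λx≤A.t) s⟧σρ = ⋃_d ⟦t⟧ (σ[x↦sσ]) (ρ[x↦d]).

By Lemma 5(1) and 5(2), this union is ⟦t[s/x]⟧σρ. ∎

**Corollary 7.** The judgement Δ ⊩ Top ≤ λx≤A.t is not derivable. If Δ ⊩ λx≤A.t ≤ λx≤A′.t′, then Δ ⊩ A ≡ A′.

*Proof.* Let σ be the identity and let ρ be constantly empty. This pair fits Δ, so Proposition 6 applies.

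The token top belongs to the value of Top and to the value of no abstraction. This proves the first claim. For the second, bd([A]) belongs to the value of the left side, hence to that of the right side. So [A] = [A′]. This gives A ≡ A′, using Lemma 4(3) if the two terms are identical. ∎

Since Δ was arbitrary, the corollary holds in every context.

## 4. Type safety

**Lemma 8.** If Γ ⊩ (λx≤A.t) s wf, then Γ ⊩ s ≤ A.

*Proof.* The premises of the last rule give λx≤A.t ≤ λx≤A′.Top and s ≤ A′ for some A′. By Corollary 7, A′ ≡ A. ∎

**Proposition 9.** The systems ⊢ and ⊩ have the same well-formed contexts and terms. Moreover, Γ ⊢ t ◁wf u holds if and only if Γ ⊩ t ◁ u.

*Proof.* Deleting the extra premises turns a strict derivation into an ordinary one. Conversely, we prove two claims by simultaneous induction on ordinary derivations:

- well-formed contexts and terms are strictly well-formed;
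- if Γ ⊢ t ◁ u and both t and u are strictly well-formed in Γ, then Γ ⊩ t ◁ u.

In the well-formedness rule for applications, each subtyping premise comes with well-formedness premises for both sides. Apply the first claim to those, then the second claim to the subtyping premise. The other well-formedness rules are immediate.

In trans, the first claim applies to the middle term. In app, the subterms are strictly well-formed by Lemma 4(1).

In fun, we first obtain Γ ⊩ A ≡ A′. The body t′ is strictly well-formed in Γ, x≤A′, hence in Γ, x≤A by Lemma 4(4). The induction hypothesis now applies to the bodies.

In β, Lemma 8 supplies the missing premise. The remaining rules are immediate. ∎

**Proof of Theorem 1.** By Proposition 9, we may work in the strict system.

*Preservation.* Induct on the position of the redex.

- Suppose (λx≤A.u) s → u[s/x]. Lemma 8 gives s ≤ A. By Lemma 4(4) the contractum is well-formed, so the strict β rule applies.
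- Suppose u s → u′ s′ by a step in one component. Induction and reflexivity give u ≡ u′ and s ≡ s′. For some A we have u′ ≤ u ≤ λx≤A.Top and s′ ≤ s ≤ A. So u′ s′ is well-formed, and app applies.
- For a step in the body of an abstraction, use the induction hypothesis and fun.
- For a step A → A′ in its bound, the induction hypothesis gives A ≡ A′. The body remains well-formed under x≤A′ by Lemma 4(4), and fun applies.

*Inversion.* By Corollary 7, only the claim about bodies remains. Write v and v′ for the two abstractions and work in Γ, x≤A. Rules fun and top give v ≤ λx≤A.Top and v′ ≤ λx≤A′.Top. Also x ≤ A ≡ A′. So v x and v′ x are well-formed. Preservation and app give t ≡ v x ≤ v′ x ≡ t′.

*Progress.* A closed application has the form v s₁ … sₙ with n ≥ 1, where v is Top or an abstraction. Since v s₁ is well-formed, v ≤ λx≤A.Top for some A. By Corollary 7, v is not Top. ∎

## 5. The construction behind both counterexamples

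We build a looping term whose inferred type contains the next iteration of the loop.

The system λ∗ has terms ∗, x, Πx:A.B, λx:A.M and M N, with the following rules. We also write A → B for a non-dependent product.

| Rule | Premises | Conclusion |
|---|---|---|
| axiom | | ∅ ⊢ ∗ : ∗ |
| start | Γ ⊢ A : ∗ | Γ, x:A ⊢ x : A |
| weakening | Γ ⊢ M : B and Γ ⊢ A : ∗ | Γ, x:A ⊢ M : B |
| product | Γ ⊢ A : ∗ and Γ, x:A ⊢ B : ∗ | Γ ⊢ Πx:A.B : ∗ |
| abstraction | Γ, x:A ⊢ M : B and Γ ⊢ Πx:A.B : ∗ | Γ ⊢ λx:A.M : Πx:A.B |
| application | Γ ⊢ M : Πx:A.B and Γ ⊢ N : A | Γ ⊢ M N : B[N/x] |
| conversion | Γ ⊢ M : A, Γ ⊢ B : ∗ and A =β B | Γ ⊢ M : B |

We use these standard facts [1]. Reduction is confluent. Typing is preserved by well-typed substitution and by reduction of the subject, the type or the context. If Γ ⊢ M : A, then Γ ⊢ A : ∗.

### 5.1 A looping term

We use Coquand's variant [4] of Hurkens' paradox [9]. As in constructions of looping combinators [5, 10], we insert a function f at each call. Work in the context o:∗, f:o→o.

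For a type X, put TX = (X→∗)→∗. For g : X→Y, put

  Tg = λF:TX. λq:Y→∗. F (λx:X. q (g x)),

which has type TX → TY. Define

- U = ΠX:∗. (TX→X) → X;
- in = λF:TU. λX:∗. λg:TX→X. g (T(λx:U. x X g) F), of type TU → U;
- out = λx:U. x (TU) (T in), of type U → TU.

Abbreviate δx = in (out x) and pᵟ = λx:U. p (δx). Unfolding gives

  out (in F) p =β (T in) ((T out) F) p =β F pᵟ.

Next define

- Q = λx:U. Πp:U→∗. p (δx) → out x p → o;
- R = λp:U→∗. Πx:U. p x → out x p → o;
- x₀ = in R.

The preceding equation gives

  out (δx) p =β out x pᵟ  and  out x₀ p =β R pᵟ.  (1)

The first equation of (1) justifies two typings:

- if u : Q x, then u♯ = λp:U→∗. u pᵟ has type Q (δx);
- if v : R p, then v⁺ = λx:U. v (δx) has type R pᵟ.

With the second equation, we obtain

- a = λp:U→∗. λu:p (δx₀). λv:R pᵟ. f (v x₀ u v⁺), of type Q x₀;
- c = λx:U. λu:Q x. λv:out x Q. f (u Q u♯ v), of type R Q;
- L = c x₀ a c⁺, of type o.

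### 5.2 Doubling

The following translation is a variant of unary parametricity [2] in which the first component may depend on the second. Give each variable x two copies x° and x•, which are its two translations. For j ∈ {°, •}, put

- ∗° = ∗ and ∗• = λX:∗. X→∗;
- (Πx:A.B)° = Πx°:A°. Πx•:A• x°. B°;
- (Πx:A.B)• = λg:(Πx:A.B)°. Πx°:A°. Πx•:A• x°. B• (g x° x•);
- (λx:A.M)ʲ = λx°:A°. λx•:A• x°. Mʲ;
- (M N)ʲ = Mʲ N° N•.

The context Γ² replaces each declaration x:A of Γ by x°:A°, x•:A• x°.

**Lemma 10.** If Γ ⊢ M : A, then Γ² ⊢ M° : A° and Γ² ⊢ M• : A• M°.

*Proof.* Induction on M gives (M[N/x])ʲ = Mʲ[N°/x°, N•/x•]. Hence both translations preserve β-conversion.

Now induct on the derivation. For a judgement A : ∗, the claim amounts to A° : ∗ and A• : A°→∗. This gives the axiom, start and weakening cases. It also gives the product case, since g x° x• : B°.

For an abstraction, the first claim is immediate. The term (λx:A.M)• has type Πx°:A°. Πx•:A• x°. B• M°. This is convertible to (Πx:A.B)• (λx:A.M)°, which is a type by the induction hypothesis for the second premise.

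For an application, M° N° N• has type B°[N°/x°, N•/x•] = (B[N/x])°. The type of M• reduces to Πx°:A°. Πx•:A• x°. B• (M° x° x•). Hence M• N° N• has type (B[N/x])• (M N)°.

For conversion from A to B, we have A° =β B° and A• M° =β B• M°. The induction hypothesis for B : ∗ shows that the two targets are types. ∎

Write h for the variable f•. Apply Lemma 10 to L and reduce the types in the context. We get

  Θ ⊢ L° : o°  and  Θ ⊢ L• : o• L°,  (2)

where Θ consists of the four declarations

  o° : ∗,
  o• : o° → ∗,
  f° : ΠX:o°. o• X → o°,
  h : ΠX:o°. Πz:o• X. o• (f° X z).

Theorems 2 and 3 come from two instantiations of Θ.

### 5.3 An invariant of all reducts

The functions a• and c• take six arguments, of which the fourth and sixth are again functions of this kind. We record this with a grammar. The index i counts the arguments still expected, so the fourth and sixth arguments are received at i = 3 and i = 1.

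For a finite set Z of variables other than h, and 0 ≤ i ≤ 6, define sets of terms Eᵢ(Z) and Gᵢ(Z) inductively. The letter C stands for either E or G. The terms A and N are arbitrary unless restricted.

- **(S1)** Gᵢ(Z) ⊆ Eᵢ(Z), and Z ⊆ E₆(Z).
- **(S2)** If i ≥ 1 and e ∈ Cᵢ(Z), then e N ∈ Cᵢ₋₁(Z), provided N ∈ E₆(Z) when i ∈ {1,3}.
- **(S3)** If i ∈ {2,4,5,6}, x ∉ Z and e ∈ Cᵢ₋₁(Z), then λx:A.e ∈ Cᵢ(Z).
- **(S4)** If i ∈ {1,3} and e ∈ Gᵢ₋₁(Z∪{x}), then λx:A.e ∈ Gᵢ(Z).
- **(S5)** If e ∈ E₀(Z), then h N e ∈ G₀(Z).

Every member of Gᵢ(Z) contains h free.

**Lemma 11.**

1. Eᵢ(∅) = Gᵢ(∅), and Cᵢ(Z) is monotone in Z.
2. If e ∈ Cᵢ(Z) and x ∉ Z∪{h}, then e[N/x] ∈ Cᵢ(Z) for every N.
3. If e ∈ Cᵢ(Z∪{x}) and N ∈ E₆(Z), then e[N/x] ∈ Cᵢ(Z).
4. Cᵢ(Z) is closed under β-reduction.
5. L• ∈ G₀(∅).

*Proof.* Parts 1–3 are inductions on membership. For the equality in part 1, the variable clause is empty, (S2) and (S3) preserve G, and (S4) and (S5) produce members of G. In part 3, the variable case is the assumption on N, and monotonicity is used under (S4).

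For part 4, induct on membership again. A step inside an unrestricted subterm preserves membership. A step inside a restricted subterm is covered by the induction hypothesis. The only other possibility is a root redex (λx:A.e) N formed by (S2). Its operator comes from (S3) or (S4), and we apply part 2 or part 3 respectively.

For part 5, we make two observations.

- If g• ∈ E₆(Z), then (g⁺)• and (g♯)• lie in E₆(Z). Both have the form λy°. λy•. g• N° N•, with annotations omitted.
- If g•, g₁• and g₂• lie in E₆(Z), then (g N g₁ g₂)• = g• N° N• g₁° g₁• g₂° g₂• lies in E₀(Z).

By these and (S5), the translated bodies of a and c lie in G₀({u•, v•}). Adding the six binders gives a•, c• ∈ G₆(∅). The two observations then give L• ∈ E₀(∅) = G₀(∅). ∎

## 6. Expansion Postponement is false

Let ⊢ᵣ be λ∗ with the conversion rule replaced by the *reduction rule*:

  if Γ ⊢ᵣ M : A and A ↠ B, then Γ ⊢ᵣ M : B.

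Expansion Postponement asserts that Γ ⊢ M : A implies Γ ⊢ᵣ M : A′ for some reduct A′ of A. Some formulations add the premise B : ∗ to the reduction rule. That only removes derivations, so our counterexample covers them too.

Let Γ₀ be the context

  P : ΠX:∗. (∗→X) → ∗,
  h : ΠX:∗. Πz:X. P X (λy:∗. z).

Let θ fix h and substitute

  o° := ∗,  o• := λX:∗. X,  f° := λX:∗. λz:X. P X (λy:∗. z).

In Γ₀, these terms have the types required by Θ, up to conversion. Put m = L•θ. By (2) and the abstraction rule,

  Γ₀ ⊢ λy:∗. m : ∗ → L°θ.  (3)

By Lemma 11(5) and 11(2), m ∈ G₀(∅). We show that λy:∗. m has no type under ⊢ᵣ.

Call a context *good* if it begins with Γ₀. We use the following generation property. Remove the final weakening and reduction steps from a derivation of Γ ⊢ᵣ M : B. What remains ends with the rule for the outermost constructor of M. It concludes Γ′ ⊢ᵣ M : B′, where Γ′ is a prefix of Γ and B′ ↠ B. If Γ is good and h is free in M, then Γ′ is good, because it must declare h.

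Define sets of types as follows, where P ∉ Z.

- 𝒯₀(Z) consists of the terms P N (λy:∗. e) with e ∈ E₀(Z).
- For i ≥ 1, 𝒯ᵢ(Z) consists of the terms Πx:A.B with B ∈ 𝒯ᵢ₋₁(Z′). Here Z′ = Z∪{x} if i ∈ {1,3}, and Z′ = Z otherwise.

By induction on i, these sets inherit parts 2–4 of Lemma 11, for substitution of variables other than P.

**Lemma 12.** If Γ is good, e ∈ Gᵢ(Z) and Γ ⊢ᵣ e : B, then B ∈ 𝒯ᵢ(Z).

*Proof.* Induct on the membership of e, using generation. Final reduction steps are harmless because 𝒯ᵢ(Z) is closed under reduction.

*(S5).* Let e = h N e′. The declared type of h is normal, so it is the only type of h. Every type of h N therefore has the form Πz:N₁. P N₂ (λy:∗. z), with N₁ and N₂ reducts of N. So B is a reduct of P N₂ (λy:∗. e′), which lies in 𝒯₀(Z).

*(S3), (S4).* Let e = λx:A.e′. Then B is a reduct of Πx:A.B′, where e′ has type B′ in a good context. Apply the induction hypothesis to e′.

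*(S2).* Let e = e′ N with e′ ∈ Gᵢ₊₁(Z). Then B is a reduct of B′[N/x], where e′ has type Πx:A.B′ in a good context. By induction this product lies in 𝒯ᵢ₊₁(Z). If i+1 ∈ {1,3}, then N ∈ E₆(Z) and we use part 3 of Lemma 11. Otherwise we use part 2. In both cases B′[N/x] ∈ 𝒯ᵢ(Z). ∎

**Proof of Theorem 3.** Suppose some term λy:∗. e with e ∈ G₀(∅) has a ⊢ᵣ-derivation in a good context. Among all such terms, contexts and derivations, choose a derivation of least height. By generation it has proper subderivations of

  Γ, y:∗ ⊢ᵣ e : B  and  Γ ⊢ᵣ Πy:∗. B : ∗,

with Γ good. By Lemma 12, B = P N (λy′:∗. e′) for some e′ ∈ E₀(∅) = G₀(∅).

Apply generation to the second subderivation, first at the product and then at the application B. Both terms contain h free. We obtain a subderivation that types λy′:∗. e′ in a good context. This contradicts minimality.

So no such derivation exists. In particular, the term typed in (3) has no ⊢ᵣ-type in Γ₀. ∎

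Abstracting over P and h gives a closed counterexample.

## 7. Hutchins' commutation conjecture is false

We return to Pure Subtype Systems. The *spine* of a term is the path from its root through operators of applications and bodies of abstractions. It ends at the *head*, which is a variable or Top.

Hutchins' algorithmic system consists of the following simultaneously defined relations. Each step is taken in the context extended by the binders above its position.

- An *equivalence step* t ⟶ₑ t′ rewrites any subterm Top s to Top, or rewrites any subterm (λx≤A.u) s to u[s/x] provided s ≤ₐ⁺ A.
- A *subtype step* t ⟶ₛ t′ is an equivalence step or a *promotion*. A promotion replaces the head variable by its bound, or replaces a subterm on the spine by Top.
- *Algorithmic subtyping* t ≤ₐ u holds if t ↠ₛ v and u ↠ₑ v for some v. Its transitive closure is ≤ₐ⁺.

The conjecture states that if t₀ ↠ₑ t₁ and t₀ ↠ₛ t₂, then there is a v with t₁ ↠ₛ v and t₂ ↠ₑ v.

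**Lemma 13.** If Γ ⊩ t ≤ u, then t ≤ₐ⁺ u in Γ.

*Proof.* By induction, a derivation of ≡ gives a chain of equivalence steps and their inverses. A derivation of ≤ gives a chain of subtype steps and inverse equivalence steps. For fun, first transform the body under the old bound, then transform the bound. For app, transform the operator and then the argument. For β, the induction hypothesis for s ≤ A gives the side condition. The other cases are immediate. Each link of such a chain is an instance of ≤ₐ. ∎

Hutchins' embedding ⟨·⟩ of λ∗ [8] sends ∗ to Top and commutes with variables and application. It sends both Πx:A.B and λx:A.B to λx≤⟨A⟩.⟨B⟩, and it sends a declaration x:A to x≤⟨A⟩. It preserves substitution and β-steps.

**Lemma 14.** If Γ ⊢ M : A in λ∗, then ⟨Γ⟩ ⊩ ⟨M⟩ ≤ ⟨A⟩.

*Proof.* Induct on the derivation, omitting the brackets. The axiom and product cases use top. The start, weakening and abstraction cases use var, Lemma 4(2) and fun.

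For application, we have M ≤ λx≤A.B ≤ λx≤A.Top and N ≤ A. So M N and (λx≤A.B) N are well-formed, and M N ≤ (λx≤A.B) N ≡ B[N/x].

For conversion, both types are well-formed by induction, and they have a common reduct by confluence. They are equivalent by Theorem 1(2). ∎

Define

  I = λy≤Top. y,  K = λy≤Top. Top,  box w = λk≤K. k w,

with k fresh. If w is well-formed, so is box w, since k ≤ K and w ≤ Top. Moreover,

  s ≤wf box w implies s I ≤wf w.  (4)

Indeed, s ≤ box w ≤ λk≤K.Top and I ≤ K. So s I and (box w) I are well-formed, and s I ≤ (box w) I ↠ w. Theorem 1(2) gives (4).

**Proof of Theorem 2.** Work in the context b≤Top.

*Step 1: a subtype of b.* Define a substitution κ by

  o° := b,
  o• := λX≤b. box X,
  f° := λX≤b. λz≤box X. z I,
  h := λX≤b. λz≤box X. box (z I).

We check that κ : (b≤Top) → ⟨Θ⟩, one declaration at a time. Each required bound is well-formed by Lemma 4(4) applied to the earlier declarations. By Theorem 1(2), it is equivalent to its reducts.

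- The first two bounds are Top and λX≤b.Top. Use top and fun.
- The third reduces to λX≤b. λz≤box X. b. Under these binders, (4) gives z I ≤ X ≤ b.
- The fourth reduces to κ(h) itself.

By (2), Lemma 14 and substitution, ⟨L°⟩κ ≤wf b and ⟨L•⟩κ ≤wf box (⟨L°⟩κ). So (4) gives

  (⟨L•⟩κ) I ≤wf b.  (5)

*Step 2: the invariant.* Define E′ᵢ(Z) and G′ᵢ(Z) by (S1)–(S4), now for terms of the subtype calculus. Define a further set W(Z) simultaneously, replacing (S5) by these clauses:

- if e ∈ E′₀(Z), then e I ∈ W(Z);
- if w ∈ W(Z), then I w ∈ W(Z) and box w ∈ G′₀(Z).

Parts 1–4 of Lemma 11 hold for the primed sets, and parts 2–4 for W(Z), by the same inductions. There are two new root redexes. The first is I w → w. The second is e I where e ∈ E′₀(Z) is an abstraction. Then e = box w, and the contractum is I w. Both contracta lie in W(Z).

These sets are also closed under Top s → Top, since such a redex can occur only within an unrestricted subterm. So W(∅) is closed under equivalence steps.

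Now κ(h) N e ↠ box (e I). By induction on membership, it follows that for e ∈ Cᵢ(Z), with Z disjoint from the variables of Θ, the term ⟨e⟩κ reduces to a member of C′ᵢ(Z). By Lemma 11(5), ⟨L•⟩κ reduces to some n ∈ G′₀(∅).

Put t = n I. Then t ∈ W(∅), and t ≤wf b by (5) and preservation.

*Step 3: no term reachable from t by subtype steps has head b.* The head of a member of G′ᵢ(Z) is the variable k of a box. Since E′₀(∅) = G′₀(∅), the head of a member of W(∅) is such a k or the variable y of a copy of I. Their bounds, K and Top, both have head Top. So every promotion from W(∅) gives a term with head Top.

Every subtype step preserves the property of having head Top. Hence each term reachable from t lies in W(∅) or has head Top. None has head b.

*Step 4: conclusion.* The term b admits no equivalence step, so t ≤ₐ b fails by Step 3.

The term t₀ = (λy≤b.y) t is well-formed, and t ≤ₐ⁺ b by Lemma 13. Therefore

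  t₀ ⟶ₑ t  and  t₀ ⟶ₛ (λy≤b.b) t.

Every term reachable from (λy≤b.b) t by equivalence steps has head b. By Step 3, no such term is reachable from t. So the two relations do not commute. ∎

## 8. Scope

Theorem 1 concerns Hutchins' rule fun, which requires equivalent bounds. The model does not validate a contravariant rule, and we make no claim about that extension. Theorem 2 is consistent with [11], whose calculus excludes the promotion used in Step 4. Theorem 3 concerns the standard abstraction rule, for which the conjecture was posed.
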